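\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\creals}{{^{\omega}}2}
\newcommand{\breals}{{^{\omega}}\omega}
\newcommand{\restrict}{\mathord{\upharpoonright}}
\newcommand{\bDelta}{\mathbf{\Delta}}
\newcommand{\bSigma}{\mathbf{\Sigma}}
\newcommand{\bbP}{\mathbb{P}}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}

\newtheoremstyle{hdefinition}{\topsep}{\topsep}{\upshape}{}{\bfseries}{.}{ }%
  {\thmnumber{#2 }\thmname{#1}\thmnote{ \rm(#3)}}
\newtheoremstyle{hnotation}{\topsep}{\topsep}{\upshape}{}{\bfseries}{.}{ }%
  {\thmname{#1}\thmnote{ \rm#3}}

\theoremstyle{hdefinition}
\newtheorem{df}[thrm]{Definition}
\newtheorem{remark}[thrm]{Remark}
\theoremstyle{hnotation}
\newtheorem{notation}{Notation}

\begin{document}

\title{The universally measurable sets can be exactly the $\bDelta^{1}_{2}$ sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
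\maketitle

\begin{abstract}
Answering a question of Mauldin, Larson, Neeman and Shelah proved that the number of universally measurable sets of reals can be the continuum. Larson and Shelah later found a model, with continuum $\aleph_{2}$, in which these sets form a proper subclass of $\bDelta^{1}_{2}$. We show that the universally measurable sets can be exactly the $\bDelta^{1}_{2}$ sets, and that, forcing over $L$, the continuum can at the same time be any infinite cardinal $\kappa$ with $\kappa^{\aleph_{1}} = \kappa$. This restriction on the continuum is necessary. In our models a set is universally measurable just in case both it and its complement are unions of $\aleph_{1}$ many compact sets. We also prove in {\sf ZFC} that there is a universally measurable set of reals without the Baire property, which answers a 1983 question of Mauldin, Preiss and Weizs\"{a}cker.
\end{abstract}

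\vspace{\baselineskip}

The \emph{universally measurable} subsets of a Polish space are those which belong to the domain of the completion of every finite Borel measure. The \emph{universally null} sets are those to which all atomless finite Borel measures give outer measure zero. Hausdorff constructed a universally null set of size $\aleph_{1}$, and its subsets give $2^{\aleph_{1}}$ many universally measurable sets. In 1978 Mauldin asked whether the number of universally measurable sets must exceed $\mathfrak{c} = 2^{\aleph_{0}}$. Larson, Neeman and Shelah \cite{LNS} showed that it is equal to $\mathfrak{c}$ after $\kappa$ many random reals are added, where $\kappa = \kappa^{\mathfrak{c}}$. Larson and Shelah \cite{LS} then obtained an extension of $L$ in which every universally measurable set is $\bDelta^{1}_{2}$. Their countable support iteration gives $\mathfrak{c} = \aleph_{2}$, and in their model some $\bDelta^{1}_{2}$ sets are not universally measurable (Remark 6.3 of \cite{LS}; see Section 2 of \cite{Zo}).

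We show that the two classes can coincide, with no bound on the continuum. Suppose that {\sf CH} holds, that $\omega_{1}^{L[a]} = \omega_{1}$ for some real $a$, and that $\kappa$ is an infinite cardinal with $\kappa^{\aleph_{1}} = \kappa$. Our main result, Theorem \ref{mainthrm}, gives a cardinal-preserving extension in which $\mathfrak{c} = \kappa$ and \emph{a subset of a Polish space is universally measurable if and only if it is $\bDelta^{1}_{2}$}. Every model of this last statement satisfies $\mathfrak{c}^{\aleph_{1}} = \mathfrak{c}$ and has a real $a$ with $\omega_{1}^{L[a]} = \omega_{1}$. The model of \cite{LS} also satisfies an analogous inclusion for category. Ours does not, and Remark \ref{catrem} shows that this cannot be avoided.

The plan of the proof is that of \cite{LS}: each universally measurable set becomes a union of $\aleph_{1}$ many Borel sets, and each set of $\aleph_{1}$ many reals becomes $\bSigma^{1}_{2}$. From \cite{LS} we also take the idea of coding along a ladder system, with a chain of elementary submodels used to step over the ladder; these devices go back to \cite{DS, Sh}. The measures induced by names are used as in \cite{LNS}, and products of perfect sets inside sets of positive measure are used as in \cite{CiPa}. The new ingredient is a partial order in which each coding real looks at only $\aleph_{1}$ many other coordinates, and which adds $\kappa$ many random reals alongside the coding. It is related to the non-linear iterations of Sacks forcing studied by Groszek \cite{Gr} and Kanovei \cite{Ka}.

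The last section can be read on its own. It settles the question of Mauldin, Preiss and Weizs\"{a}cker \cite{MPW} left open in \cite{LNS} and \cite{LS}, by showing in {\sf ZFC} that \emph{some universally measurable set of reals does not have the Baire property}.

\begin{notation}
We write $\mu$ for the coin-tossing measure on any space ${^{J}}2$, and $\lambda$ for the product measure on any space ${^{J}}2 \times {^{J}}(\creals)$. For $s \in {^{<\omega}}2$, $[s]$ is the set of members of $\creals$ extending $s$. Perfect sets are nonempty. The null and meager ideals are $\mathcal{N}$ and $\mathcal{M}$, and their cardinal invariants are as in \cite{BaJu}.
\end{notation}

\section{Background facts}

We use without comment that finite Borel measures on Polish spaces are inner regular with respect to compact sets, that all uncountable Polish spaces are Borel isomorphic, and that Borel isomorphisms preserve universal measurability and the class $\bSigma^{1}_{2}$ (see \cite{Ke}). The next result follows from Theorem 2.10 of \cite{LNS}, whose proof is due to Fremlin.

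\begin{thrm}\label{fremlin}
If a subset of a Polish space and its complement are both unions of fewer than $cov(\mathcal{N})$ many Borel sets, then they are universally measurable.
\end{thrm}

The following classical facts are in Chapter 25 of \cite{Je}. The first is due to Sierpi\'{n}ski and the last to Mansfield and Solovay.

\begin{thrm}\label{classical} Let $A$ be a subset of $\creals$.
\begin{enumerate}
\item If $A$ is $\bSigma^{1}_{2}$, then it is a union of $\aleph_{1}$ many Borel sets.
\item If $A$ is $\Sigma_{1}$-definable over $H(\aleph_{1})$ from a real, then it is $\bSigma^{1}_{2}$.
\item If $A$ is $\Sigma^{1}_{2}(a)$ and has no perfect subset, then $A \subseteq L[a]$.
\end{enumerate}
\end{thrm}

We need a version of the theorem of Brodski\u{\i} and Eggleston \cite{Br, Eg} on inscribing rectangles in sets of positive measure (compare Section 1.1 of \cite{CiPa}). We include a proof, since we need the lower bound on $\mu(B)$.

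\begin{lem}\label{cube}
Suppose that $Z \subseteq \creals \times {^{\omega}}(\creals)$ is Borel and $0 \leq b < \lambda(Z)$. Then there are a closed set $B$ with $\mu(B) > b$ and perfect null sets $Q_{n}$ $(n \in \omega)$ such that $B \times \prod_{n}Q_{n} \subseteq Z$.
\end{lem}

\begin{proof}
Fix $b'$ with $b < b' < \lambda(Z)$. We first show that if $\nu$ is a Borel probability measure on a compact metric space $X$, and $K \subseteq X \times \creals$ is closed with $(\nu \times \mu)(K) > b'$, then $K$ contains a set $K' \times Q$, where $K'$ is closed, $\nu(K') > b'$ and $Q$ is perfect and null.

Let $K^{z} = \{ v \mid (v,z) \in K\}$. For some $\epsilon > 0$ the set $T = \{ z \mid \nu(K^{z}) > b' + \epsilon\}$ is uncountable. The formula
$$\rho(z,z') = dist(z,z') + \nu(K^{z} \bigtriangleup K^{z'})$$
defines a separable metric on $T$. After removing countably many points we may assume that $T$ has no $\rho$-isolated points. Fix numbers $j(i) < i$ $(i > 0)$ taking each value in $\omega$ infinitely often, and choose distinct $z_{i} \in T$ with $\rho(z_{i}, z_{j(i)}) < \epsilon 2^{-i}$ for $i > 0$. Then $K' = \bigcap_{i}K^{z_{i}}$ has measure at least $\nu(K^{z_{0}}) - \epsilon > b'$. The closure of $\{z_{i} : i \in \omega\}$ is perfect. Let $Q$ be a perfect null subset of it. Since $K$ is closed, $K' \times Q \subseteq K$.

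Now take a compact $K_{0} \subseteq Z$ of measure greater than $b'$. Removing one coordinate at a time, we get compact sets $K_{n} \subseteq \creals \times {^{\omega \setminus n}}(\creals)$ of measure greater than $b'$ and perfect null sets $Q_{n}$ with $K_{n+1} \times Q_{n} \subseteq K_{n}$, where $Q_{n}$ occupies coordinate $n$. The projections of the sets $K_{n}$ to the first factor decrease, so their intersection $B$ has measure at least $b'$. Each point of $B \times \prod_{n}Q_{n}$ is a limit of points of $K_{0}$, and hence is in $K_{0}$.
\end{proof}

\begin{lem}\label{pieces}
Assume {\sf CH}. There are pairwise disjoint perfect null sets $P_{\eta} \subseteq \creals$ $(\eta < \omega_{1})$ such that
\begin{itemize}
\item each set $[s]$ contains some $P_{\eta}$,
\item in Lemma \ref{cube}, the sets $Q_{n}$ can always be chosen from $\{P_{\eta} : \eta < \omega_{1}\}$.
\end{itemize}
\end{lem}

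\begin{proof}
Choose the first $\omega$ many sets to meet the first requirement. For the second it is enough to treat the $\aleph_{1}$ many pairs $(Z,b)$ with $Z$ compact and $b$ rational, and we do so one at a time. Given $(Z,b)$, remove from $Z$ the points $(r,z)$ such that $z$ is not injective or some $z(n)$ lies in one of the countably many sets already chosen. This removes a null Borel set. Apply Lemma \ref{cube} to what remains. The resulting sets $Q_{n}$ are disjoint from each other and from the earlier sets, and we add them to the list.
\end{proof}

\section{The coding forcing}\label{forcingsec}

In this section we assume {\sf CH} and fix an infinite cardinal $\kappa$ with $\kappa^{\aleph_{1}} = \kappa$. We also fix sets $P_{\eta}$ as in Lemma \ref{pieces} and, for each countable limit ordinal $\delta$, a cofinal set $C_{\delta} \subseteq \delta$ with increasing enumeration $\langle C_{\delta}(n) : n \in \omega\rangle$.

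\begin{remark}\label{defrem}
If there is a real $a$ such that every real is in $L[a]$, we make these choices canonically. We represent compact sets by trees, list the pairs $(Z,b)$ in the order $<_{L[a]}$, and always take the $<_{L[a]}$-least object which works. The requirements in Lemma \ref{pieces} are arithmetic in the trees involved. So the sequence of trees for the sets $P_{\eta}$ and the sequence of sets $C_{\delta}$ are $\Sigma_{1}$-definable from $a$ over $L_{\omega_{1}}[a]$. They are then $\Sigma_{1}$-definable from $a$ over the $H(\aleph_{1})$ of any extension with the same $\omega_{1}$.
\end{remark}

\subsection{Runs and terms}

For $\eta < \omega_{1}$ and $d,z \in \creals$, let $h_{\eta}(d,z)$ be the image of $\langle d(0), z(0), d(1), z(1), \ldots\rangle$ under the homeomorphism from $\creals$ to $P_{\eta}$ given by the splitting nodes of the tree of $P_{\eta}$. Then $h_{\eta} \colon \creals \times \creals \to P_{\eta}$ is a homeomorphism, and
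\begin{equation}\label{contract}
h_{\eta}(d,z)\restrict (n+1) \text{ depends only on $\eta$, $d$ and $z \restrict n$.}
\end{equation}

\begin{df}
Let $\delta$ and $\theta$ be countable ordinals. A \emph{$\theta$-run of length $\delta$} is a sequence $\langle y_{\xi} : \xi \leq \delta\rangle$ in $\creals$ such that
\begin{itemize}
\item for each $\xi < \delta$ there are $\eta < \theta$ and $d_{\xi} \in \creals$ with $y_{\xi} = h_{\eta}(d_{\xi}, y_{\xi+1})$,
\item $y_{\gamma} = \lim_{n} y_{C_{\gamma}(n)}$ for each limit ordinal $\gamma \leq \delta$.
\end{itemize}
We say that $y_{0}$ \emph{starts} the run. As the sets $P_{\eta}$ are disjoint, $x = y_{0}$ determines all the reals $y_{\xi}$ and $d_{\xi}$, independently of $\delta$ and $\theta$. We denote them by $y_{\xi}(x)$ and $d_{\xi}(x)$.
\end{df}

We regard the reals $d_{\xi}(x)$ as the information coded by $x$. By induction on $\delta$, the reals which start a $\theta$-run of length $\delta$ form a Borel set, on which the functions $y_{\xi}$ $(\xi \leq \delta)$ and $d_{\xi}$ $(\xi < \delta)$ are Borel. The Borel codes given by this induction keep their meaning in forcing extensions.

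\begin{notation}
Let $\Omega = {^{\kappa}}2 \times {^{\kappa}}(\creals)$. For $w = (r,x) \in \Omega$ and $J \subseteq \kappa$, let $w \restrict J = (r \restrict J, x \restrict J)$. A function on $\Omega$ has \emph{support} $J$ if its value at $w$ depends only on $w \restrict J$. A function from $\Omega$ to a Polish space is \emph{Baire} if it is a Borel function of $w \restrict J$ for some countable $J$; this $J$ can be taken inside any given support. We use the same words for subsets of $\Omega$ and of ${^{\kappa}}2$. Baire sets and functions are reinterpreted in extensions by means of their codes. Inclusions between Baire sets are preserved when this is done.
\end{notation}

There are $\kappa$ many $\omega_{1}$-sequences of Baire functions from $\Omega$ to $\creals$. Since $\kappa$ has cofinality greater than $\omega_{1}$, the functions in any one of these sequences have a common support which is bounded in $\kappa$. So we may fix sets $I_{\alpha}$ and Baire functions $c_{\alpha,\xi} \colon \Omega \to \creals$ $(\alpha < \kappa$, $\xi < \omega_{1})$ such that
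\begin{itemize}
\item $I_{\alpha} \subseteq \alpha$, $|I_{\alpha}| \leq \aleph_{1}$ and each $c_{\alpha,\xi}$ has support $I_{\alpha}$,
\item every $\omega_{1}$-sequence of Baire functions from $\Omega$ to $\creals$ is $\langle c_{\alpha,\xi} : \xi < \omega_{1}\rangle$ for some $\alpha < \kappa$.
\end{itemize}
Our forcing will add a point $w = (r,x)$ of $\Omega$ such that $d_{\xi}(x(\alpha)) = c_{\alpha,\xi}(w)$ for all $\alpha$ and $\xi$. The function $r$ will supply the random reals.

Let $\mathcal{L}$ be the set of $\tau \colon \creals \to \creals$ such that, for each $n$, $\tau(z)\restrict n$ depends only on $z \restrict n$. With the uniform topology $\mathcal{L}$ is a compact metric space. Composition and evaluation are continuous, and the relations $v \in range(\tau)$ and $range(\tau) \subseteq range(\tau')$ are closed.

\begin{df}\label{termdef}
Let $\alpha < \kappa$ and $\delta < \omega_{1}$. An \emph{$\alpha$-term of height $\delta$} is a Baire function $t \colon \Omega \to \mathcal{L}$ with support $I_{\alpha}$ for which there is a $\theta < \omega_{1}$ such that, whenever $w \in \Omega$, $z \in \creals$ and $v = t(w)(z)$,
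\begin{itemize}
\item $v$ starts a $\theta$-run of length $\delta$,
\item $y_{\delta}(v) = z$,
\item $d_{\xi}(v) = c_{\alpha,\xi}(w)$ for all $\xi < \delta$.
\end{itemize}
We let $K_{t}(w)$ be the compact set $range(t(w))$. For $\alpha$-terms $t$ and $t'$ we write $t' \leq t$ if $K_{t'}(w) \subseteq K_{t}(w)$ for all $w \in \Omega$.

The term $t$ is \emph{$n$-narrow} if, for each $w$, the members of $K_{t}(w)$ all have the same first $n$ digits. It \emph{puts $s$ at $\gamma$} if $\gamma < \delta$ and $y_{\gamma}(v) \in [s]$ for all $w \in \Omega$ and $v \in K_{t}(w)$.
\end{df}

The only term of height $0$ is the \emph{trivial} term, whose value is always the identity function. If $t' \leq t$, then the height $\delta'$ of $t'$ is at least the height of $t$. Otherwise $y_{\delta'}$ would map $K_{t}(w)$ into a countable union of sets $P_{\eta}$, which is null, while it maps $K_{t'}(w)$ onto $\creals$. It follows that being $n$-narrow and putting $s$ at $\gamma$ both pass from $t$ to $t'$.

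\begin{remark}\label{steprem}
If $t$ is an $\alpha$-term of height $\delta$ and $\eta < \omega_{1}$, then
$$t^{\eta}(w)(z) = t(w)\big(h_{\eta}(c_{\alpha,\delta}(w), z)\big)$$
defines an $\alpha$-term $t^{\eta} \leq t$ of height $\delta + 1$, and $K_{t^{\eta}}(w) \subseteq t(w)[P_{\eta}]$. If $P_{\eta} \subseteq [s]$, then $t^{\eta}$ puts $s$ at $\delta$. By (\ref{contract}), applying this operation $n$ times gives an $n$-narrow term.
\end{remark}

Terms of limit height come from the following lemma.

\begin{lem}\label{fusion}
Suppose that
\begin{itemize}
\item $\delta$ is a countable limit ordinal,
\item $L_{n}$ $(n \in \omega)$ are finite subsets of $C_{\delta}$ whose union is cofinite in $C_{\delta}$,
\item $t_{s}$ $(s \in {^{<\omega}}2)$ are $\alpha$-terms, and $t_{s'} \leq t_{s}$ whenever $s'$ extends $s$,
\item for each $s \in {^{n}}2$, $t_{s}$ is $n$-narrow and puts $s$ at each $\gamma \in L_{n}$.
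\end{itemize}
Then there is an $\alpha$-term $t$ of height $\delta$ such that $t(w)(z) \in K_{t_{z \restrict n}}(w)$ for all $w$, $z$ and $n$.
\end{lem}

\begin{proof}
By compactness and narrowness, $\bigcap_{n}K_{t_{z \restrict n}}(w)$ has exactly one member $v$. Let $t(w)(z) = v$. The first $n$ digits of $v$ are those of $t_{z \restrict n}(w)(\langle 0,0,\ldots\rangle)$. So $t(w) \in \mathcal{L}$, and $t$ is Baire with support $I_{\alpha}$.

Let $\theta < \omega_{1}$ witness Definition \ref{termdef} for every $t_{s}$. For cofinally many $\gamma < \delta$, $v$ starts a $\theta$-run of length $\gamma$ with $d_{\xi}(v) = c_{\alpha,\xi}(w)$ for $\xi < \gamma$. Moreover $y_{\gamma}(v) \restrict n = z \restrict n$ for $\gamma \in L_{n}$. Since each $L_{n}$ is finite, the reals $y_{C_{\delta}(i)}(v)$ converge to $z$. Thus $v$ starts a $\theta$-run of length $\delta$, and $y_{\delta}(v) = z$.
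\end{proof}

\begin{lem}\label{extend}
Let $t$ be an $\alpha$-term of height $\beta$, and let $\beta \leq \delta < \omega_{1}$.
\begin{enumerate}
\item There is an $\alpha$-term $t' \leq t$ of height $\delta$.
\item If $s \in {^{n}}2$, $\beta + n \leq \delta$ and $L \subseteq [\beta, \delta)$ is finite, then $t'$ can be chosen to be $n$-narrow and to put $s$ at each $\gamma \in L$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (2) for $\delta$ follows from part (1) for the ordinals up to and including $\delta$. Indeed, fix $\eta$ with $P_{\eta} \subseteq [s]$, and begin by applying the operation $t \mapsto t^{\eta}$ $n$ times. For each $\gamma \in L \setminus (\beta + n)$, in increasing order, use (1) to reach height $\gamma$ and apply the operation once more. Finally use (1) to reach height $\delta$.

We prove (1) by induction on $\delta$, for all $t$ at once. Remark \ref{steprem} gives the successor step. If $\delta > \beta$ is a limit, choose $\beta = \delta_{0} < \delta_{1} < \cdots$ cofinal in $\delta$ with $\delta_{n-1} + n \leq \delta_{n}$. Let $L_{0} = \emptyset$ and $t_{\emptyset} = t$. For $n > 0$ let $L_{n} = C_{\delta} \cap [\delta_{n-1}, \delta_{n})$, and for $s \in {^{n}}2$ use (2) to choose an $n$-narrow $t_{s} \leq t_{s \restrict (n-1)}$ of height $\delta_{n}$ which puts $s$ at each member of $L_{n}$. Now apply Lemma \ref{fusion}.
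\end{proof}

\subsection{The partial order}

\begin{df}
A \emph{system} is a sequence $\varphi = \langle \varphi_{\alpha} : \alpha < \kappa\rangle$ such that each $\varphi_{\alpha}$ is an $\alpha$-term and the set $dom(\varphi)$ of $\alpha$ for which $\varphi_{\alpha}$ is nontrivial is countable. We write $\psi \preceq \varphi$ if $\psi_{\alpha} \leq \varphi_{\alpha}$ for all $\alpha$, and we let
$$[\varphi] = \{ (r,x) \in \Omega \mid x(\alpha) \in K_{\varphi_{\alpha}}(r,x) \text{ for all } \alpha < \kappa\}.$$
The conditions of $\bbP$ are the pairs $p = (B, \varphi)$, where $B \subseteq {^{\kappa}}2$ is Baire, $\mu(B) > 0$ and $\varphi$ is a system. We let
$$[p] = [B,\varphi] = \{ (r,x) \in [\varphi] \mid r \in B\},$$
and we set $q \leq p$ if and only if $[q] \subseteq [p]$.
\end{df}

The sets $[\varphi]$ and $[p]$ are Baire. If $B' \subseteq B$ and $\psi \preceq \varphi$, then $[B',\psi] \subseteq [B,\varphi]$.

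Given a system $\varphi$, define $\Phi_{\varphi} \colon \Omega \to \Omega$ by letting $\Phi_{\varphi}(r,z) = (r,x)$, where
$$x(\alpha) = \varphi_{\alpha}(r,x)(z(\alpha)).$$
This is a recursion on $\alpha$, because $\varphi_{\alpha}$ has support $I_{\alpha} \subseteq \alpha$. The range of $\Phi_{\varphi}$ is $[\varphi]$. By induction each $x(\alpha)$ is a Baire function of $(r,z)$, so preimages of Baire sets under $\Phi_{\varphi}$ are Baire. The preimage of $[B,\varphi]$ has measure $\mu(B)$.

\begin{remark}\label{closedrem}
Call $Y \subseteq \kappa$ \emph{closed} if $I_{\alpha} \subseteq Y$ for all $\alpha \in Y$. Ordinals below $\kappa$ are closed, and each $J \subseteq \kappa$ is contained in a closed set of size at most $|J| + \aleph_{1}$. Let $\varphi \restrict J$ be the system which agrees with $\varphi$ on $J$ and is trivial elsewhere. For closed $Y$, the recursion above gives the following.
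\begin{enumerate}
\item $\Phi_{\varphi}(w) \restrict Y$ depends only on $w \restrict Y$, and $\Phi_{\varphi} = \Phi_{\varphi \restrict (\kappa \setminus Y)} \circ \Phi_{\varphi \restrict Y}$.
\item $[\varphi \restrict Y]$ has support $Y$. If $(r,x) \in [\varphi \restrict Y]$, then there is a point $(r,x') \in [\varphi]$ with $x' \restrict Y = x \restrict Y$, namely $\Phi_{\varphi \restrict (\kappa \setminus Y)}(r,x)$.
\end{enumerate}
\end{remark}

The next lemma lets us pass from $\leq$ to $\preceq$ without losing any measure.

\begin{lem}\label{mix}
Suppose that $(B,\psi) \in \bbP$, $\varphi$ is a system and $[B,\psi] \subseteq [\varphi]$. Then there is a system $\psi' \preceq \varphi$ with $(B,\psi') \leq (B,\psi)$.
\end{lem}

\begin{proof}
By Lemma \ref{extend} we may shrink $\psi$ so that each $\psi_{\alpha}$ is at least as high as $\varphi_{\alpha}$, and then choose $\varphi'_{\alpha} \leq \varphi_{\alpha}$ of the same height as $\psi_{\alpha}$. Let
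$$\psi'_{\alpha}(w) = \begin{cases} \psi_{\alpha}(w) & \text{if } K_{\psi_{\alpha}}(w) \subseteq K_{\varphi_{\alpha}}(w),\\ \varphi'_{\alpha}(w) & \text{otherwise.}\end{cases}$$
The two cases define Baire sets with support $I_{\alpha}$, so $\psi'_{\alpha}$ is an $\alpha$-term of the same height as $\psi_{\alpha}$. Hence $\psi'$ is a system, and $\psi' \preceq \varphi$.

Fix $w = (r,x) \in [B,\psi']$. We show by induction on $\alpha$ that $x(\alpha) \in K_{\psi_{\alpha}}(w)$. Suppose that this holds below $\alpha$, and let $v$ be any member of $K_{\psi_{\alpha}}(w)$. By Remark \ref{closedrem}(2), with $Y = \alpha + 1$, there is a point $(r,x') \in [B,\psi]$ with $x' \restrict \alpha = x \restrict \alpha$ and $x'(\alpha) = v$. This point is in $[\varphi]$, so $v \in K_{\varphi_{\alpha}}(r,x') = K_{\varphi_{\alpha}}(w)$. Thus the first case applies at $w$, and $x(\alpha) \in K_{\psi'_{\alpha}}(w) = K_{\psi_{\alpha}}(w)$.
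\end{proof}

\begin{lem}\label{positive}
Suppose that $\varphi$ is a system, $Z \subseteq \Omega$ is Baire and $0 \leq b < \lambda(\Phi_{\varphi}^{-1}(Z))$. Then there is a condition $(B,\psi)$ with $\mu(B) > b$ and $[B,\psi] \subseteq Z$.
\end{lem}

\begin{proof}
Let $u$ be a countably infinite support for $\Phi_{\varphi}^{-1}(Z)$. By Lemma \ref{pieces} there are a Baire set $B \subseteq {^{\kappa}}2$ with $\mu(B) > b$ and ordinals $\eta(\alpha)$ $(\alpha \in u)$ such that $\Phi_{\varphi}(r,z) \in Z$ whenever $r \in B$ and $z(\alpha) \in P_{\eta(\alpha)}$ for all $\alpha \in u$. Let $\psi_{\alpha}$ be $(\varphi_{\alpha})^{\eta(\alpha)}$ for $\alpha \in u$, and $\varphi_{\alpha}$ otherwise. By Remark \ref{steprem}, each member of $[B,\psi]$ is $\Phi_{\varphi}(r,z)$ for such a pair $(r,z)$.
\end{proof}

Lemma \ref{positive} allows us to treat $\bbP$ in the manner of the forcings with positive Borel sets in \cite{Zap}.

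\begin{lem}\label{point}
Let $G \subseteq \bbP$ be a $V$-generic filter. In $V[G]$ there is a point $w_{G} = (r_{G}, x_{G})$ of $\Omega$ such that, for each Baire set $Z$ in $V$, $w_{G} \in Z$ if and only if $[p] \subseteq Z$ for some $p \in G$. In particular, $p \in G$ if and only if $w_{G} \in [p]$.
\end{lem}

\begin{proof}
If $p = (B,\varphi)$ and $[p]$ is covered by Baire sets $Z_{n}$ $(n \in \omega)$, then some $\Phi_{\varphi}^{-1}([p] \cap Z_{n})$ has positive measure. By Lemma \ref{positive} there is then a $q \leq p$ with $[q] \subseteq Z_{n}$. Let $U$ be the family of ground model Baire sets containing $[p]$ for some $p \in G$. By genericity, $U$ contains exactly one set from each complementary pair, and it contains the union of a ground model $\omega$-sequence if and only if it contains a member of the sequence. Give each binary digit of $w_{G}$ the value chosen by $U$. The lemma follows by induction on a code for $Z$.
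\end{proof}

\subsection{Preserving cardinals}

\begin{lem}\label{cc}
The partial order $\bbP$ has cardinality $\kappa$ and is $\aleph_{2}$-c.c.
\end{lem}

\begin{proof}
By {\sf CH} and the bound on $|I_{\alpha}|$, there are only $\aleph_{1}$ many $\alpha$-terms for each $\alpha$. So $|\bbP| = \kappa^{\aleph_{0}} = \kappa$. Given conditions $(B_{i}, \varphi^{i})$ $(i < \omega_{2})$, we may assume by {\sf CH} that the sets $dom(\varphi^{i})$ form a $\Delta$-system and that the systems $\varphi^{i}$ agree on its root. There are $i \neq j$ with $\mu(B_{i} \cap B_{j}) > 0$. If $\psi$ consists of the nontrivial terms of $\varphi^{i}$ and of $\varphi^{j}$, then $(B_{i} \cap B_{j}, \psi)$ is below both conditions.
\end{proof}

\begin{thrm}\label{proper}
The partial order $\bbP$ is proper.
\end{thrm}

\begin{proof}
Let $\chi_{0} < \chi$ be sufficiently large regular cardinals, and let $N$ be a countable elementary submodel of $H(\chi)$ containing $H(\chi_{0})$. All submodels are assumed to contain $\bbP$ and the sequences used to define it. Fix $(B,\varphi) \in \bbP \cap N$. We will find an $N$-generic condition below it. Let
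\begin{itemize}
\item $\delta = N \cap \omega_{1}$,
\item $\langle \alpha_{n} : 0 < n < \omega\rangle$ list $N \cap \kappa$ without repetition, and $u_{n} = \{\alpha_{1}, \ldots, \alpha_{n}\}$,
\item $\langle D_{n} : 0 < n < \omega\rangle$ list the dense open subsets of $\bbP$ in $N$, each infinitely often,
\item $S_{n}$ be the set of functions from $u_{n}$ to ${^{n}}2$, and $\epsilon_{n} = 2^{-n}/|S_{n}|$.
\end{itemize}

For a system $\psi$, let $\mathcal{B}_{n}(\psi) = \{ E \mid (E,\psi) \in D_{n}\}$, and let $m_{n}(\psi)$ be the largest measure of the union of a countable subset of $\mathcal{B}_{n}(\psi)$. Since $D_{n}$ is open, $\psi' \preceq \psi$ implies that $\mathcal{B}_{n}(\psi') \supseteq \mathcal{B}_{n}(\psi)$. Call $\psi$ \emph{$n$-saturated} if $m_{n}(\psi') \leq m_{n}(\psi) + \epsilon_{n}$ for all $\psi' \preceq \psi$. As $m_{n}$ is bounded by $1$, every system has an $n$-saturated system $\preceq$-below it. Every system $\preceq$-below an $n$-saturated one is $n$-saturated.

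An \emph{$n$-array} consists of an $\alpha$-term $t_{\alpha,s}$ for each $\alpha \in u_{n}$ and $s \in {^{n}}2$, together with a system $\varphi^{n}$. For $\sigma \in S_{n}$, the array determines the system $\varphi^{\sigma}$ whose term at $\alpha$ is $t_{\alpha,\sigma(\alpha)}$ if $\alpha \in u_{n}$, and $\varphi^{n}_{\alpha}$ otherwise. We choose recursively an $n$-array in $N$ and a limit ordinal $\delta_{n} < \delta$ greater than the heights of all its terms. The $0$-array is $\varphi^{0} = \varphi$, and $\delta_{0}$ is any suitable ordinal in $N$.

Let $n > 0$. Choose a countable $M \prec H(\chi_{0})$ in $N$ which contains the $(n-1)$-array, $u_{n}$, $D_{n}$, $\delta_{n-1}$ and $C_{\delta}(n)$. Let $\delta_{n} = M \cap \omega_{1}$ and $L_{n} = C_{\delta} \cap [\delta_{n-1}, \delta_{n})$. Then $L_{n}$ is a finite subset of $M$, so it belongs to $M$. We carry out the following three steps in $M$.

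First, for $\alpha = \alpha_{n}$, apply Remark \ref{steprem} $n$ times to $\varphi^{n-1}_{\alpha}$. This gives an $n$-narrow term whose height is still below $\delta_{n-1}$. Let $t_{\alpha,s}$ be this term for all $s$ of length less than $n$.

Second, for each $\alpha \in u_{n}$ and $s \in {^{n}}2$, use Lemma \ref{extend} to choose an $n$-narrow $t_{\alpha,s} \leq t_{\alpha, s \restrict (n-1)}$ which puts $s$ at each member of $L_{n}$. With $\varphi^{n} = \varphi^{n-1}$, this gives a provisional $n$-array.

Third, treat the members $\sigma$ of $S_{n}$ one after another. Choose an $n$-saturated system $\psi \preceq \varphi^{\sigma}$, replace $t_{\alpha,\sigma(\alpha)}$ by $\psi_{\alpha}$ for $\alpha \in u_{n}$, and replace $\varphi^{n}_{\alpha}$ by $\psi_{\alpha}$ for $\alpha \not\in u_{n}$. Terms only shrink in this process, so in the final $n$-array every $\varphi^{\sigma}$ is $n$-saturated. This array is in $M$, so its heights are below $\delta_{n}$. This completes stage $n$.

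The ordinals $\delta_{n}$ increase to $\delta$. For $\alpha = \alpha_{k}$, the terms $t_{\alpha,s}$ $(s \in {^{<\omega}}2)$ satisfy the hypotheses of Lemma \ref{fusion}, with $L_{n}$ taken to be empty for $n < k$. Let $\varphi^{*}_{\alpha}$ be the term given by that lemma. For $\alpha \not\in N$ let $\varphi^{*}_{\alpha}$ be trivial. Note that $dom(\varphi^{n}) \subseteq N$ for each $n$, and that $\varphi^{*}_{\alpha_{k}} \leq \varphi^{k-1}_{\alpha_{k}} \leq \varphi^{n}_{\alpha_{k}}$ for $k > n$. It follows that $\varphi^{*} \preceq \varphi$ and that, for each $n > 0$,
\begin{equation}\label{cover}
[\varphi^{*}] \subseteq \bigcup_{\sigma \in S_{n}}[\varphi^{\sigma}].
\end{equation}

We claim that $(B,\varphi^{*})$ is $N$-generic. Fix a dense open $D \in N$ and a condition $q = (B',\psi') \leq (B,\varphi^{*})$. We must show that $q$ is compatible with a member of $D \cap N$, and we may assume that $q \in D$. Choose $n$ with $D_{n} = D$ and $2^{-n} < \mu(B')$. By (\ref{cover}) there is a $\sigma \in S_{n}$ such that
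$$\lambda\big(\Phi_{\psi'}^{-1}([q] \cap [\varphi^{\sigma}])\big) \geq \mu(B')/|S_{n}| > \epsilon_{n}.$$
Lemma \ref{positive} gives a condition $(B'',\psi'')$ with $\mu(B'') > \epsilon_{n}$ and $[B'',\psi''] \subseteq [q] \cap [\varphi^{\sigma}]$. By Lemma \ref{mix} we may assume that $\psi'' \preceq \varphi^{\sigma}$.

Let $\mathcal{E} \in N$ be a countable subset of $\mathcal{B}_{n}(\varphi^{\sigma})$ whose union has measure $m_{n}(\varphi^{\sigma})$. Since $(B'',\psi'') \leq q \in D$, we have $\mathcal{E} \cup \{B''\} \subseteq \mathcal{B}_{n}(\psi'')$. As $\varphi^{\sigma}$ is $n$-saturated,
$$\mu\Big(B'' \setminus \bigcup\mathcal{E}\Big) \leq \epsilon_{n} < \mu(B'').$$
So $\mu(B'' \cap E) > 0$ for some $E \in \mathcal{E}$. The condition $(B'' \cap E, \psi'')$ is below both $q$ and $(E,\varphi^{\sigma})$, and the latter is in $D \cap N$.
\end{proof}

Lemma \ref{cc} and Theorem \ref{proper} show that $\bbP$ preserves all cardinals and cofinalities. Properness also has its usual consequence for names.

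\begin{lem}\label{read}
Let $\dot{y}$ be a $\bbP$-name for a member of an uncountable Polish space $X$ in $V$. For densely many $q \in \bbP$ there is a Baire function $f \colon \Omega \to X$ such that $q$ forces $\dot{y} = f(w_{G})$.
\end{lem}

\begin{proof}
We may assume that $X = \creals$. Given $p$, take $N$ as in the previous proof with $p, \dot{y} \in N$, and let $q \leq p$ be $N$-generic. Let $f(w)(k) = 1$ if and only if $w \in [p']$ for some $p' \in \bbP \cap N$ which forces $\dot{y}(k) = 1$. If $q \in G$, then each $\dot{y}(k)$ is decided by a member of $G \cap N$, so $\dot{y}_{G} = f(w_{G})$ by Lemma \ref{point}.
\end{proof}

\section{Universally measurable sets in the extension}

We keep the assumptions of Section \ref{forcingsec} for the next three results, and we let $G \subseteq \bbP$ be a $V$-generic filter.

\begin{lem}\label{arith}
In $V[G]$, $cov(\mathcal{N}) = 2^{\aleph_{0}} = 2^{\aleph_{1}} = \kappa$.
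\end{lem}

\begin{proof}
By Lemma \ref{cc} there are $\kappa^{\aleph_{1}} = \kappa$ many nice names for subsets of $\omega_{1}$. So it suffices to show that $cov(\mathcal{N}) \geq \kappa$. The usual coding of null $G_{\delta}$ sets gives a Borel set $H \subseteq \creals \times \creals$ such that, in every extension, all sections $H_{y}$ are null and each null set is contained in one of them.

Let $\dot{y}_{i}$ $(i < \rho)$ be names for members of $\creals$, where $\rho < \kappa$ is a cardinal. For each $i$ fix a maximal antichain of conditions as in Lemma \ref{read} for $\dot{y}_{i}$, with a function for each of them. By Lemma \ref{cc}, these functions have a common closed support $Y$ of size at most $\rho + \aleph_{1} < \kappa$. Fix an injection $e \colon \omega \to \kappa \setminus Y$.

Let $f$ be one of our functions, and let $Z = \{(r,x) \mid r \circ e \not\in H_{f(r,x)}\}$. For any condition $p = (B,\varphi)$, the function $f \circ \Phi_{\varphi}$ has support $Y$, so $\Phi_{\varphi}^{-1}(Z)$ has measure $1$ by Fubini's Theorem. By Lemma \ref{positive} there is a $q$ with $[q] \subseteq [p] \cap Z$. Hence $w_{G} \in Z$. It follows that $r_{G} \circ e$ avoids the sections of $H$ given by all the names $\dot{y}_{i}$.
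\end{proof}

The measures $\nu_{w}$ in the next proof correspond to the measures used for Theorem 2.7 of \cite{LNS}.

\begin{thrm}\label{union}
In $V[G]$, every universally measurable subset of a Polish space is a union of $\aleph_{1}$ many compact sets.
\end{thrm}

\begin{proof}
It is enough to consider subsets of $\creals$. That case implies that every universally measurable subset of a Polish space is a union of $\aleph_{1}$ many Borel sets. It also implies that $\breals$ is a union of $\aleph_{1}$ many compact sets, and every nonempty Borel set is a continuous image of $\breals$.

Let $\dot{A}$ be a name which every condition forces to be a universally measurable subset of $\creals$. Let $\mathcal{K}$ be the Polish space of $\omega$-sequences of compact subsets of $\creals$. For $k \in \mathcal{K}$ we write $\bigcup k$ for the union of the sets $k(n)$. In the extension, call $k$ \emph{homogeneous} if each $k(n)$ is contained in or disjoint from $\dot{A}_{G}$. By inner regularity, every Borel probability measure on $\creals$ concentrates on $\bigcup k$ for some homogeneous $k$.

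Using {\sf CH}, fix $M \prec H(\chi)$ of size $\aleph_{1}$ which is closed under countable sequences and contains $\dot{A}$, $\bbP$ and the sequences used to define $\bbP$. Then $\omega_{1} \subseteq M$, so $Y = M \cap \kappa$ is closed. Every Baire set or function in $M$ has support $Y$. We will show that each member of $\creals$ in $V[G]$ lies in $\bigcup g(w_{G})$ for some Baire function $g \colon \Omega \to \mathcal{K}$ in $M$ such that $g(w_{G})$ is homogeneous. This suffices, as $|M| = \aleph_{1}$.

By Lemma \ref{read} we need only consider reals of the form $f(w_{G})$. So fix a Baire function $f \colon \Omega \to \creals$ and a condition $p = (B,\varphi)$. Let $\Psi = \Phi_{\varphi \restrict (\kappa \setminus Y)}$. For $w,v \in \Omega$, let $w * v$ be the point which agrees with $w$ on $Y$ and with $v$ on $\kappa \setminus Y$. Define Borel probability measures $\nu_{w}$ on $\creals$ by
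$$\nu_{w}(E) = \lambda(\{ v \in \Omega \mid f(\Psi(w * v)) \in E\}).$$
The map $w \mapsto \nu_{w}$ is a Baire function into the Polish space of such measures, and it has support $Y$. It is determined by a countable sequence from $Y$ and a real, so it belongs to $M$.

Consider the conditions $q$ for which there is a Baire function $g \colon \Omega \to \mathcal{K}$ such that $q$ forces that $g(w_{G})$ is homogeneous and $\nu_{w_{G}}(\bigcup g(w_{G})) = 1$. By Lemma \ref{read} they form a dense set, and this set is in $M$. So $M$ contains a maximal antichain of such conditions, which is a subset of $M$ by Lemma \ref{cc}. We may therefore fix such $q$ and $g$ in $M$ with $q$ compatible with $p$. The Baire set
$$W = \Big\{ w \in \Omega \Bigm| \nu_{w}\Big(\bigcup g(w)\Big) = 1\Big\}$$
has support $Y$, and $q$ forces that $w_{G} \in W$. By Lemma \ref{point} there is a condition $(B',\psi)$ with $[B',\psi] \subseteq [p] \cap [q] \cap W$.

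Let $\psi^{*}$ be the system which agrees with $\psi$ on $Y$ and with $\varphi$ on $\kappa \setminus Y$. By Remark \ref{closedrem}(2), each point of $[B',\psi^{*}]$ agrees on $Y$ with a point of $[B',\psi]$. The sets $[q]$, $W$ and $[\varphi \restrict Y]$ have support $Y$, so they all contain $[B',\psi^{*}]$. Also $B' \subseteq B$ and $[\psi^{*}] \subseteq [\varphi \restrict (\kappa \setminus Y)]$. Thus
\begin{equation}\label{amalg}
[B',\psi^{*}] \subseteq [p] \cap [q] \cap W.
\end{equation}

For $v \in \Omega$, write $w = \Phi_{\psi^{*}}(v)$. By Remark \ref{closedrem}(1), $w \restrict Y$ is determined by $v \restrict Y$, and $w = \Psi(w * v)$. Hence, once $v \restrict Y$ is fixed, so are $g(w)$ and $\nu_{w}$, and $f(w)$ has distribution $\nu_{w}$ as a function of $v \restrict (\kappa \setminus Y)$. By Fubini's Theorem, the set of $v$ for which $w \in W$ and $f(w) \not\in \bigcup g(w)$ is null. With (\ref{amalg}), this shows that the preimage under $\Phi_{\psi^{*}}$ of
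$$Z = \Big\{ w \in [B',\psi^{*}] \Bigm| f(w) \in \bigcup g(w)\Big\}$$
has measure $\mu(B') > 0$. Lemma \ref{positive} gives a condition $p'$ with $[p'] \subseteq Z$. Then $p'$ is below $p$ and $q$, and it forces that $g(w_{G})$ is homogeneous and that $f(w_{G}) \in \bigcup g(w_{G})$.
\end{proof}

\begin{thrm}\label{coding}
Suppose that there is a real $a$ such that every real of $V$ is in $L[a]$. Then in $V[G]$ every subset of $\creals$ of size at most $\aleph_{1}$ is $\bSigma^{1}_{2}$.
\end{thrm}

\begin{proof}
Fix $\alpha < \kappa$ and $\xi < \omega_{1}$. By Lemma \ref{extend}, $G$ contains a condition $(B,\varphi)$ in which $\varphi_{\alpha}$ has height greater than $\xi$. For some $\theta$, and for all $w = (r,x) \in [\varphi]$, $x(\alpha)$ starts a $\theta$-run of length $\xi + 1$ and $d_{\xi}(x(\alpha)) = c_{\alpha,\xi}(w)$. This is an inclusion between Baire sets, so it holds in $V[G]$. Therefore
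\begin{equation}\label{decode}
d_{\xi}(x_{G}(\alpha)) = c_{\alpha,\xi}(w_{G}) \quad \text{for all $\alpha < \kappa$ and $\xi < \omega_{1}$.}
\end{equation}

Now let $A$ be the set of realizations of names $\dot{y}_{i}$ $(i < \omega_{1})$ for members of $\creals$. In $V$, fix for each $i$ a maximal antichain of conditions as in Lemma \ref{read} for $\dot{y}_{i}$, with a function for each of them. By Lemma \ref{cc} we can list all the resulting pairs as $(q_{\xi}, f_{\xi})$ $(\xi < \omega_{1})$. Then $A = \{ f_{\xi}(w_{G}) \mid q_{\xi} \in G\}$. There is an $\alpha < \kappa$ such that, for all $\xi$ and $w$,
$$c_{\alpha,\xi}(w) = \begin{cases} \langle 1 \rangle^{\frown} f_{\xi}(w) & \text{if } w \in [q_{\xi}],\\ \langle 0,0,\ldots\rangle & \text{otherwise.}\end{cases}$$
By (\ref{decode}) and Lemma \ref{point}, $y \in A$ if and only if there are countable $\theta$ and $\xi$ and a $\theta$-run of length $\xi + 1$, started by $x_{G}(\alpha)$, in which $d_{\xi} = \langle 1 \rangle^{\frown} y$. Such a run is verified using countable initial segments of the two sequences in Remark \ref{defrem}. So $A$ is $\Sigma_{1}$-definable over $H(\aleph_{1})$ from $a$ and $x_{G}(\alpha)$, and Theorem \ref{classical}(2) applies.
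\end{proof}

We can now prove the main theorem.

\begin{thrm}\label{mainthrm}
Suppose that {\sf CH} holds, that $\omega_{1}^{L[a]} = \omega_{1}$ for some real $a$, and that $\kappa$ is an infinite cardinal with $\kappa^{\aleph_{1}} = \kappa$. Then there is a proper $\aleph_{2}$-c.c. forcing extension in which $cov(\mathcal{N}) = 2^{\aleph_{0}} = 2^{\aleph_{1}} = \kappa$ and the following are equivalent for each subset $A$ of a Polish space:
\begin{enumerate}
\item $A$ is universally measurable,
\item $A$ is $\bDelta^{1}_{2}$,
\item both $A$ and its complement are unions of $\aleph_{1}$ many compact sets,
\item both $A$ and its complement are unions of fewer than $\mathfrak{c}$ many Borel sets.
\end{enumerate}
If the hypothesis on $\omega_{1}$ is dropped, the same holds with (2) omitted.
\end{thrm}

\begin{proof}
In any $\bbP$-extension the cardinal equalities hold by Lemma \ref{arith}. Theorem \ref{union} gives (1) $\Rightarrow$ (3), the implication (3) $\Rightarrow$ (4) holds since $\kappa > \aleph_{1}$, and Theorem \ref{fremlin} gives (4) $\Rightarrow$ (1). This proves the last sentence of the theorem.

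Suppose now that $\omega_{1}^{L[a]} = \omega_{1}$. By {\sf CH} there is a set $T \subseteq \omega_{1}$ with $H(\aleph_{1}) \subseteq L[T]$. Code $T$ by a real $a'$, using almost disjoint coding \cite{JeSo} relative to an almost disjoint $\omega_{1}$-sequence in $L[a]$. This forcing is c.c.c. and contained in $H(\aleph_{1})$, so it preserves {\sf CH} and the equation $\kappa^{\aleph_{1}} = \kappa$. The model $L[a,a']$ contains $T$, the generic filter and all nice names for reals. Hence it contains all reals of the extension. Now force with $\bbP$ as defined in this extension. The two-step iteration is proper and $\aleph_{2}$-c.c.

In the final model, (2) $\Rightarrow$ (4) follows from Theorem \ref{classical}(1). For (1) $\Rightarrow$ (2) we may assume that $A \subseteq \creals$. By (3), $A$ is the set of branches through the members of a family of at most $\aleph_{1}$ many subtrees of ${^{<\omega}}2$. This family is $\bSigma^{1}_{2}$ by Theorem \ref{coding}, so $A$ is $\bSigma^{1}_{2}$. The same applies to the complement of $A$.
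\end{proof}

The hypotheses on $\kappa$ and $\omega_{1}$ reflect consequences of the conclusion, as the following easy observation shows.

\begin{lem}\label{necessary}
Suppose that every universally measurable set of reals is $\bSigma^{1}_{2}$. Then $\mathfrak{c}^{\aleph_{1}} = \mathfrak{c}$, and every set of $\aleph_{1}$ many reals is contained in $L[a]$ for some real $a$. In particular $\omega_{1}^{L[a]} = \omega_{1}$ for some real $a$.
\end{lem}

\begin{proof}
Let $\langle v_{\xi} : \xi < \omega_{1}\rangle$ list a universally null set without repetition. All subsets of this set are $\bSigma^{1}_{2}$, so $2^{\aleph_{1}} = \mathfrak{c}$. For any reals $b_{\xi}$ $(\xi < \omega_{1})$, the set $\{(v_{\xi}, b_{\xi}) : \xi < \omega_{1}\}$ is universally null. Indeed, given an atomless measure, only countably many $v_{\xi}$ are atoms of its first marginal, and the others form a null set for that marginal. So this set of pairs is $\bSigma^{1}_{2}$ and has no perfect subset, and Theorem \ref{classical}(3) applies.
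\end{proof}

The second conclusion of Lemma \ref{necessary} fails after uncountably many random reals are added by a measure algebra. So the random extensions of \cite{LNS} cannot be used for Theorem \ref{mainthrm}.

\begin{remark}\label{catrem}
A set is \emph{universally categorical} if all its preimages under Borel functions on $\breals$ have the Baire property. In the model of \cite{LS} all such sets are $\bDelta^{1}_{2}$. This is impossible when the universally measurable sets are exactly the $\bDelta^{1}_{2}$ sets. In that case all $\bDelta^{1}_{2}$ sets are Lebesgue measurable, so by \cite{JuSh} there is a random real over each $L[a]$. Lemma \ref{necessary} then gives $\aleph_{1} < cov(\mathcal{N}) \leq non(\mathcal{M})$. Universally null sets have size at most $\aleph_{1}$, by Theorem \ref{classical}(1), and by a theorem of Grzegorek (Theorem 2.8 of \cite{LNS}) one of them has the same size as some nonmeasurable set. This nonmeasurable set is not $\bDelta^{1}_{2}$. Having size less than $non(\mathcal{M})$, it is universally meager, and hence universally categorical (see \cite{Zak}).
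\end{remark}

\section{A universally measurable set without the Baire property}

Mauldin, Preiss and Weizs\"{a}cker \cite{MPW} asked whether the universally measurable sets of reals can all have the Baire property (Question 4.1 of \cite{LNS}). Counterexamples have been obtained from additional hypotheses, such as the existence of a medial limit, the equation $cov(\mathcal{M}) = cof(\mathcal{M})$ (see Section 4 of \cite{LNS} for both), and the weaker equation $\min\{\mathfrak{d}, non(\mathcal{N})\} = cof(\mathcal{M})$ \cite{BrLa}. They also exist in the Miller model \cite{BrLa, Go}. We show that no hypothesis is needed.

\begin{thrm}\label{baire}
There is a partition of $\breals$ into $cov(\mathcal{M})$ many nowhere dense sets such that every union of pieces is universally measurable. Some union of pieces does not have the Baire property.
\end{thrm}

We use two standard characterizations of $cov(\mathcal{M})$. The first is due to Miller and Bartoszy\'{n}ski (Theorem 2.4.1 of \cite{BaJu}); for the second see Section 7 of \cite{Bl}.

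\begin{thrm}\label{covm} The cardinal $cov(\mathcal{M})$ is equal to each of the following:
\begin{enumerate}
\item the least size of a set $\mathcal{F} \subseteq \breals$ such that for each $g \in \breals$ there is an $f \in \mathcal{F}$ with $f(i) \neq g(i)$ for all but finitely many $i$,
\item the least size of a family of dense subsets of a countable partial order such that no filter meets them all.
\end{enumerate}
\end{thrm}

The next lemma is also known (see \cite{BaSh}).

\begin{lem}\label{compactnull}
For any finite Borel measure $\nu$ on $\breals$, the union of fewer than $cov(\mathcal{M})$ many compact $\nu$-null sets is $\nu$-null.
\end{lem}

\begin{proof}
Fix $\epsilon > 0$. Consider the sets of measure less than $\epsilon$ which are finite unions of basic open sets, ordered by reverse inclusion. This partial order is countable, and the conditions covering a given compact null set are dense. By Theorem \ref{covm}(2) some filter meets the dense sets arising from our family. The union of this filter is an open set of measure at most $\epsilon$ which covers the family.
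\end{proof}

\begin{lem}\label{catch}
There are closed nowhere dense sets $F_{\alpha} \subseteq \breals$ $(\alpha < cov(\mathcal{M}))$ such that every nonzero finite Borel measure on $\breals$ gives positive measure to some $F_{\alpha}$.
\end{lem}

\begin{proof}
Let $\mathcal{F}$ witness Theorem \ref{covm}(1), and divide $\omega$ into consecutive intervals $J_{n}$ with $|J_{n}| = 2^{n}$. For $f \in \mathcal{F}$ and $m \in \omega$, the set
$$F_{f,m} = \{ x \in \breals \mid x \restrict J_{n} \neq f \restrict J_{n} \text{ for all } n \geq m\}$$
is closed and nowhere dense. We show that these sets are as required.

Let $\nu$ be a Borel probability measure on $\breals$. Let $T_{n}$ be the set of functions $s \colon J_{n} \to \omega$ such that $\nu(\{x \mid x \restrict J_{n} = s\}) \geq 2^{-n}$. Since $|T_{n}| \leq |J_{n}|$, there is a $g \in \breals$ which, for every $n$, agrees with each member of $T_{n}$ at some point of $J_{n}$. Choose $f \in \mathcal{F}$ which agrees with $g$ only finitely often. Then there is an $m \geq 2$ such that $f \restrict J_{n} \not\in T_{n}$ for all $n \geq m$, and so $\nu(F_{f,m}) \geq 1 - \sum_{n \geq m}2^{-n} > 0$.
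\end{proof}

\begin{proof}[Proof of Theorem \ref{baire}.]
With the sets $F_{\alpha}$ from Lemma \ref{catch}, let
$$A_{\alpha} = F_{\alpha} \setminus \bigcup_{\beta < \alpha}F_{\beta}.$$
Applying that lemma to point masses, we see that the sets $F_{\alpha}$ cover $\breals$. So the nonempty sets $A_{\alpha}$ partition $\breals$ into nowhere dense sets, and there must be $cov(\mathcal{M})$ many of them.

Let $\nu$ be a finite Borel measure on $\breals$. Let $\mathcal{C}$ be a maximal disjoint family of compact sets of positive measure, each contained in a single $A_{\alpha}$. Then $\mathcal{C}$ is countable, and we claim that $\bigcup \mathcal{C}$ is conull. If not, there is a compact set $K$ of positive measure disjoint from $\bigcup\mathcal{C}$. By Lemma \ref{catch}, applied to the restriction of $\nu$ to $K$, there is a least $\alpha$ with $\nu(K \cap F_{\alpha}) > 0$. The sets $K \cap F_{\beta}$ $(\beta < \alpha)$ are compact and null, so their union is null by Lemma \ref{compactnull}. Hence $K \cap A_{\alpha}$ contains a compact set of positive measure, contrary to the maximality of $\mathcal{C}$. This proves the claim. Any union of pieces meets the conull set $\bigcup\mathcal{C}$ in a countable union of compact sets, so it is $\nu$-measurable.

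The remaining assertion is a case of the theorem of \cite{BCGR} on unions of point-finite families, and we give the short argument. Choose distinct points $j(\alpha)$ $(\alpha < cov(\mathcal{M}))$ in a Bernstein subset of $\creals$, and define $\pi \colon \breals \to \creals$ by letting $\pi(x) = j(\alpha)$ for $x \in A_{\alpha}$. If all unions of pieces had the Baire property, then $\pi$ would be continuous on a dense $G_{\delta}$ set $X$. The set $\pi[X]$ would be analytic with no perfect subset, and hence countable. Then $X$ would be covered by countably many nowhere dense sets, which is impossible.
\end{proof}

Identifying $\breals$ with the irrationals, we obtain a universally measurable set $A \subseteq \mathbb{R}$ without the Baire property. By Theorem 4.2 of \cite{LNS}, $A \times \mathbb{R}$ is then a universally measurable set which cannot be given the Baire property by changing it on a universally null set. So sets of this kind also exist in {\sf ZFC}.

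\end{document}
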